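\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{pf}{Proof}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\X{{\mathcal X}}
\def\p{\partial}
\def\ii{\sqrt{-1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the Analytic Independence of Frobenius Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
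\begin{abstract}
We show that the calibration of a semisimple Frobenius manifold with an
indecomposable Stokes matrix and an infinite reflection group satisfies no
holomorphic relation besides the universal ones, and we give a criterion for several
calibrations to be independent over the canonical coordinates. We apply this to
Fano manifolds and to isolated hypersurface singularities.
\end{abstract}
\maketitle

\section{Introduction}

Frobenius manifolds were defined by Dubrovin \cite{d1} as a geometric form of the
WDVV equations. A semisimple one is determined by finitely many monodromy data, the
main part of which is a Stokes matrix $S$, and its potential $\F$ is a transcendent of
Painlev\'e type \cite{d2}. For simple and simple elliptic singularities, $\F$ is
expressed by polynomials and quasi-modular forms. It is natural to ask whether the other
potentials coming from geometry are special in any such sense: do they satisfy
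differential equations besides WDVV and homogeneity, and are they related to each other?
For the projective plane, the question of an expression by classical functions
was raised by Manin \cite{man}.

In dimension $n=3$ the WDVV equations reduce to a sixth Painlev\'e equation, whose
classical solutions are known by \cite{w,dm,maz}. For Painlev\'e equations with generic
parameters, the algebraic independence of distinct solutions is proved in \cite{np,n}.
For arbitrary $n$, the finite orbits of the braid group on Stokes matrices are
treated in \cite{mi,st}, which restricts the algebraic potentials. However, we know of no
published result which determines the relations satisfied by a given transcendental
potential in arbitrary dimension.

The first part of this paper settles this problem when the reflection group is
infinite. A Frobenius manifold has a calibration
$\Theta=1+\Theta_1z+\Theta_2z^2+\cdots$, where $\Theta_1$ is the Hessian of $\F$.
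The universal relations among the $\Theta_l$, namely unitarity and homogeneity, define
an affine variety $\X$. We say that $S$ is {\it of infinite type} if the reflections
defined by $S+S^T$ generate an infinite group modulo the radical of this form.

\begin{thm*}[Theorem \ref{main}, Corollary \ref{trdeg}]
Let $M_1,\dots,M_m$ be calibrated semisimple Frobenius manifolds of dimension $n\ge3$,
locally identified by their canonical coordinates. Assume that their Stokes matrices
are indecomposable and of infinite type. If $m\ge2$, assume also that each $S+S^T$ has
rank at least three and that no two of the Stokes matrices agree up to signs.
Then a holomorphic function on $\X^{(1)}\times\dots\times\X^{(m)}$ which vanishes on
the calibrations vanishes at all nearby tuples with common canonical coordinates.
In particular, the calibrations generate a field of transcendence degree
\[
n+m\cdot\frac{n(n-1)}{2}.
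\]
\end{thm*}

No genericity of the monodromy data is assumed, and the relations need not be
polynomial. The last hypothesis is necessary, since two calibrations with the same Stokes matrix
generate the same field (Proposition \ref{same}).

The case $m=1$ says that a differential equation satisfied by $\F$ is satisfied by all
nearby solutions of WDVV with the same spectrum (Corollary \ref{pde}). The case $m\ge2$,
applied to the branches of one potential, shows that its Hessian cannot be expressed
algebraically through solutions of linear systems with coefficients algebraic in the
canonical coordinates (Corollary \ref{linear}).

The second part verifies the hypotheses for Fano manifolds of dimension at least two with
convergent semisimple quantum cohomology, and for all isolated hypersurface singularities
which are neither simple nor simple elliptic. In many cases the result takes the
following form:

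\begin{cor*}[Corollary \ref{examples}]
Let $\F$ be the potential of a del Pezzo surface, of an orbifold projective line
$\PP^1_{a_1,a_2,a_3}$ with $\sum1/a_i<1$, or of a plane curve singularity which is neither
simple nor simple elliptic. Then no non-zero entire function vanishes on the
$n(n+1)/2$ second derivatives of $\F$.
\end{cor*}

In particular, Kontsevich's third order equation for the numbers of rational plane
curves cannot be replaced by one of lower order, and these numbers satisfy no linear
recurrence with polynomial coefficients (Corollary \ref{kontsevich}).

For the proof, we extend the calibrations to a boundary where two canonical coordinates
coincide. The expansion there has the form found by Jimbo \cite{j} for the sixth Painlev\'e
equation (see \cite{tx} for higher rank). It shows that a relation persists along the
Zariski closure of an orbit of a Dehn twist. Replacing a Dehn twist by a flow is an idea of
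Goldman \cite{g}, which was applied to the sixth Painlev\'e equation by Cantat--Loray \cite{cl}.

\section{Notations and Terminologies}

\subsection{Calibrations}
\begin{defn}
A {\it spectrum} of rank $n$ is a tuple $(H,\eta,\mu,R)$. Here $H$ is an $n$-dimensional
$\CC$-vector space with a non-degenerate symmetric form $\eta$, whose adjoint is denoted by $*$,
$\mu$ is a diagonalizable endomorphism, $R=\sum_{l\ge1}R_l$, and
\[
\mu^*=-\mu,\quad [\mu,R_l]=lR_l,\quad R_l^*=(-1)^{l+1}R_l .
\]
Set $y(z):=z^\mu z^R$ and $B(z):=zy'y^{-1}=\mu+\sum R_lz^l$.
\end{defn}

\begin{defn}
Denote by $\X$ the set of series $\Theta=1+\sum_{l\ge1}\Theta_lz^l$ in ${\rm End}(H)[[z]]$ such that
$\Theta(-z)^*\Theta(z)=1$ and $Y:=\Theta y$ satisfies
\begin{equation}\label{ode}
Y'=\left(U+\frac{\mu}{z}\right)Y
\end{equation}
for some $U\in{\rm End}(H)$.
\end{defn}

The equation \eqref{ode} means that $U=\Theta_1+[\Theta_1,\mu]+R_1$ and
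\begin{equation}\label{rec}
(l-{\rm ad}\,\mu)\Theta_l=U\Theta_{l-1}-\sum_{j=1}^{l}\Theta_{l-j}R_j,\quad l\ge2,
\end{equation}
where $\Theta_0=1$. Hence $U^*=U$, and every $\Theta_l$ is a polynomial in a fixed finite number of the coefficients.
We regard $\X$ as a reduced affine variety. By \eqref{rec}, $\Theta(z)$ is holomorphic on $\X\times\CC$.

Let $M$ be a Frobenius manifold of charge $d$ with flat coordinates $t^\alpha$, unit $e$ and Euler field $E$.
We always assume that $\mu:=1-d/2-\nabla E$ is diagonalizable. Let $H$ be the space of flat vector fields and
$C_\alpha:=\p_\alpha\circ$. By \cite[Lecture 2]{d2}, there exist $R$ and, locally, a holomorphic map
$\Theta:M\to\X$ such that
\begin{equation}\label{cal}
\p_\alpha\Theta=zC_\alpha\Theta,\quad U=E\circ{}.
\end{equation}
It is called a {\it calibration}. We normalize the flat coordinates and the potential by
\begin{equation}\label{pot}
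t=\Theta_1e,\quad \F=\tfrac12\eta(\Theta_1e,\Theta_2^*e)-\tfrac12\eta(\Theta_3e,e).
\end{equation}
Indeed, \eqref{cal} and $\Theta_2+\Theta_2^*=\Theta_1^2$ give
\begin{equation}\label{grad}
\p_\alpha\F=\eta(\Theta_2^*e,\p_\alpha),\quad \p_\alpha\p_\beta\F=\eta(\Theta_1\p_\alpha,\p_\beta).
\end{equation}

\subsection{Stokes matrices}
Put $K:=e^{2\pi\ii\mu}e^{2\pi\ii R}$ and
\[
[v,v']:=\eta\bigl(y(e^{\pi\ii}z)v,\,y(z)v'\bigr),\quad (v,v'):=[v,v']+[v',v].
\]
Since $B(-z)^*=-B(z)$, these forms do not depend on $z$. One has $[v,v']=[v',Kv]$.
The word orthogonal will refer to $(\ ,\ )$.

\begin{defn}[cf. \cite{b}]
A basis $c=(c_1,\dots,c_n)$ of $H$ is {\it semi-orthonormal} if $[c_i,c_i]=1$ and $[c_j,c_i]=0$ for $j>i$.
Denote by $\B$ the variety of such bases. The {\it Stokes matrix} of $c$ is $S=(s_{ij})$ with $s_{ij}:=[c_i,c_j]$.
We call $c$ and $S$
\begin{enumerate}
\item {\it indecomposable} if $c$ is not a union of two non-empty mutually orthogonal subsets,
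\item {\it of infinite type} if the reflections $r_i(v):=v-(v,c_i)c_i$ generate an infinite group of
automorphisms of the quotient of $H$ by the radical of $(\ ,\ )$.
\end{enumerate}
\end{defn}

The linearized equations of $\B$ can be solved successively for the variations of $c_1,c_2,\dots$ with arbitrary
right hand sides. So $\B$ is smooth of dimension $n(n-1)/2$. In the basis $c$, we have $S+S^T=S(1+K)$ and the
well-known identity $-K=r_1\cdots r_n$. Two Stokes matrices {\it agree up to signs} if they are conjugate by a
diagonal matrix with entries $\pm1$.

The changes of signs of the $c_i$ act on $\B$. So does the braid group $B_n$, whose generator $\sigma_i$ replaces
$(c_i,c_{i+1})$ by $(c_{i+1},\,c_i-s_{i,i+1}c_{i+1})$. These actions preserve (i) and (ii).
We shall often use the following fact: any members of $c$ can be brought, in their order, to any consecutive
positions by a braid which changes only the other members.

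\subsection{Monodromy data}
Set $\C:=\{u\in\CC^n\mid \re u_1<\dots<\re u_n\}$.

\begin{defn}
We say that $\Theta\in\X$ has {\it data} $(u,c)\in\C\times\B$ if the vectors $e^{-u_iz}\Theta(z)y(z)c_i$ converge to a
basis of $H$ as $z\to\infty$, $0\le\arg z\le\pi$. There is at most one such $\Theta$ (see Proposition \ref{bundle}),
and we denote it by $\Theta(u,c)$.
\end{defn}

\begin{prop}\label{standard}
The following hold.
\begin{enumerate}
\item If the eigenvalues $u_i$ of $U$ have distinct real parts, then $\Theta$ has data $(u,c)$, and the limits above are
eigenvectors of $U$. The basis $c$ is unique up to signs and is locally holomorphic in $\Theta$.
\item For a calibration of a semisimple Frobenius manifold, the $u_i$ are local coordinates, called canonical, and $c$ is
locally constant.
\item If $\Theta(u,c)$ exists for one $u$, then it continues meromorphically in $u$ to the universal covering of the space of
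$n$ distinct unordered points of $\CC$. Its continuation along a loop is $\Theta(u,\beta c)$, where $\beta\in B_n$
depends only on the loop, and every $\beta$ occurs.
\end{enumerate}
\end{prop}
\begin{pf}
See Lectures 3 and 4 of \cite{d2}, and \cite{mal}.
\qed
\end{pf}

Given $m$ spectra of rank $n$, we mark the objects attached to them by superscripts $(1),\dots,(m)$. For
${\bf c}=(c^{(k)})\in\prod\B^{(k)}$, we write $\Theta(u,{\bf c})$ for the tuple $(\Theta(u,c^{(k)}))$.
We can now state the main theorem:

\begin{thm}\label{main}
Let $n\ge3$ and let every $c^{(k)}$ be indecomposable and of infinite type. If $m\ge2$, assume that the forms
$(\ ,\ )^{(k)}$ have rank at least three and that no two of the $S^{(k)}$ agree up to signs.
Let $f$ be a holomorphic function on $\prod\X^{(k)}$ such that $f(\Theta(u,{\bf c}))=0$ for $u$ in a non-empty
open subset of $\C$. Then, for all ${\bf c}'$ in a neighborhood of ${\bf c}$, we have $f(\Theta(u,{\bf c}'))=0$
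wherever $\Theta(u,{\bf c}')$ exists.
\end{thm}

\begin{rem}
We claim nothing for finite reflection groups, where the conclusion can fail, as it does for polynomial potentials.
For $n=3$, forms of rank two give Picard's solutions \cite{maz}, which are related by the multiplication formulas for
elliptic functions. This is the reason for the assumption on the rank.
\end{rem}

\section{Extension to the boundary}

In this section, we shall construct a holomorphic family in $\X$ which extends the $\Theta(u,c)$ to $u_i=u_{i+1}$.

\subsection{The model of rank two}
Let $s\ne\pm2$. Choose $\nu\in\CC$ such that
\begin{equation}\label{nu}
4\sin^2\pi\nu=s^2,\quad 0\le\re2\nu\le1,\quad \im\nu>0\ \text{ if }\re 2\nu=1 .
\end{equation}
Consider the spectrum on $\CC^2$ given by $\widehat\eta$, $\widehat\mu$ and $R=0$, where
\[
\widehat\eta=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\widehat\mu=\begin{pmatrix}-\nu&0\\0&\nu\end{pmatrix},\quad
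\widehat U=\begin{pmatrix}w&a\\b&w\end{pmatrix},\quad
D_\tau=\begin{pmatrix}\tau&0\\0&\tau^{-1}\end{pmatrix}.
\]
Since $2\nu$ is not a non-zero integer, every $\widehat U$ comes from a unique element $\widehat\Theta$ of the corresponding
variety $\X$, and $\widehat\Theta$ is entire in $(z,w,a,b)$. The $D_\tau$ preserve $[\ ,\ ]$ and form the group of
rotations for $(\ ,\ )$.

\begin{lem}\label{model}
There is a semi-orthonormal basis $\widehat c$ of $\CC^2$ with $[\widehat c_1,\widehat c_2]=s$ such that, for $\re x>0$ and
\begin{equation}\label{ab}
a=\tfrac12\tau^2x^{1+2\nu},\quad b=\tfrac12\tau^{-2}x^{1-2\nu},
\end{equation}
the element $\widehat\Theta$ has data $((w-x/2,w+x/2),D_\tau\widehat c)$.
\end{lem}
\begin{pf}
Let $\Theta^{\circ}$ be the element for $(w,a,b)=(0,\frac12,\frac12)$, and let $\widehat c$ be its basis. The trace of $K$ is
$2-[\widehat c_1,\widehat c_2]^2=2\cos2\pi\nu$, so we may assume that $[\widehat c_1,\widehat c_2]=s$. For \eqref{ab} we have
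\[
\widehat\Theta(z)z^{\widehat\mu}=e^{wz}D_\tau x^{-\widehat\mu}\,\Theta^{\circ}(xz)(xz)^{\widehat\mu}D_\tau^{-1}.
\]
This proves the statement for $x>0$. By Proposition \ref{standard} (i), it extends to $\re x>0$.
\qed
\end{pf}

\subsection{Vector bundles on the projective line}
We consider two families. In each, $H$ is an ordered direct sum of {\it blocks}, and $P(z):H\to\CC^n$ is
block-diagonal and depends on a parameter $p$. Let $e_1,\dots,e_n$ be the standard basis of $\CC^n$.
\begin{enumerate}
\item[(I)] $p=(u,c)\in\C\times\B$. The blocks are the lines $\CC c_j$, and $Pc_j=e^{u_jz}e_j$.
\item[(II)] Fix $c\in\B$ and $i$ with $s:=s_{i,i+1}\ne\pm2$. The blocks are the lines $\CC c_j$, $j\ne i,i+1$, where
$Pc_j=e^{u_jz}e_j$, and the plane $\Pi=\CC c_i\oplus\CC c_{i+1}$. We identify $\Pi$ with $\CC^2$ by
$(c_i,c_{i+1})\mapsto\widehat c$, and put $P=\widehat\Theta(z)z^{\widehat\mu}$ on it. The parameter
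$p=((u_j)_{j\ne i,i+1},w,a,b)$ runs over the connected open set
\[
\dots<\re u_{i-1}<\re w-\sqrt{|ab|},\quad \re w+\sqrt{|ab|}<\re u_{i+2}<\cdots.
\]
\end{enumerate}
We give $\CC^n$ the direct sum $\eta'$ of the standard forms on the lines and of $\widehat\eta$. Note that
$P'P^{-1}=U'+\mu'/z$ for block-diagonal constant matrices $U'$ and $\mu'$.

\begin{prop}\label{bundle}
There is a vector bundle $\E_p$ of degree zero on $\PP^1$, holomorphic in $p$, which is trivial if and only if there is
$\Theta_p\in\X$ such that $\Theta_pyP^{-1}$ has an invertible limit as $z\to\infty$, $0\le\arg z\le\pi$.
This happens on the complement of an analytic subset, where $\Theta_p$ is unique and holomorphic in $p$.
\end{prop}
\begin{pf}
We work locally in $p$. For small $\epsilon>0$, put $G_+:=Py^{-1}$ on the sector $-\epsilon<\arg z<\pi+\epsilon$, and
$G_-(z):=(G_+(-z)^*)^{-1}$ on the opposite sector.

The form $[v,v']_0:=\eta'(P(e^{\pi\ii}z)v,P(z)v')$ is the block-diagonal part of $[\ ,\ ]$. Define $N$ by
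$[Nv,v']_0=[v,v']$. Then $N-1$ maps each block to the sum of the later ones, and $G_-=PNy^{-1}$ near $\arg z=\pi$.
By Gronwall's inequality, $e^{-wz}\widehat\Theta z^{\widehat\mu}$ and its inverse are
$O(e^{(\sqrt{|ab|}+\epsilon)|z|})$. Hence $J:=G_-G_+^{-1}=PNP^{-1}$ tends to $1$ exponentially near the negative real axis.
Since $J(-z)=J(z)^*$, the same holds near the positive real axis.

By the Malgrange--Sibuya theorem with parameters (\cite{mal}, \cite[Chapter 6]{sib}), for large $|z|$ and after decreasing $\epsilon$,
there are $T_\pm=1+O(1/z)$ on the two sectors, holomorphic in $(z,p)$, such that $T_+=T_-J$.
Then $G:=T_+G_+=T_-G_-$ is single-valued. Let $\E_p$ be the bundle with transition matrix $G$. Its global sections are the
entire maps $g:\CC\to H$ such that $G_\pm g$ are bounded at infinity in the respective closed half-planes. For such $g$,
\[
G_\pm g=\ell(g)+O(1/z)
\]
on the two sectors, for some $\ell(g)\in\CC^n$. Since $G(-z)^*G(z)=G_-(-z)^*T_-(-z)^*T_+(z)G_+(z)$ in the upper half-plane,
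$\det G(-z)\det G(z)$ has a non-zero limit. So $\E_p$ has degree zero.

Therefore $\E_p$ is non-trivial exactly when it has a non-zero section vanishing at $z=0$, which is an analytic condition on $p$.
If it is trivial, let $\Theta_p^{-1}$ be the matrix of global sections which equals $1$ at $z=0$. It is holomorphic in $p$, and
$G_+\Theta_p^{-1}$ has an invertible limit. For two global sections, $\eta(g(-z),\widetilde g(z))$ is bounded, hence constant. This gives
$\Theta_p(-z)^*\Theta_p(z)=1$. For $Y=\Theta_py$, the function $Y'Y^{-1}-\mu/z$ is entire. It is bounded, because
$Y=(\Theta_pG_+^{-1})P=(\Theta_pG_-^{-1})PN$. Thus $\Theta_p\in\X$.

Conversely, if $\Theta\in\X$ has the stated property, then $G_\pm\Theta^{-1}$ have invertible limits by unitarity. So $\Theta^{-1}$
trivializes $\E_p$ and $\Theta=\Theta_p$.
\qed
\end{pf}

In the family (I) we have $\Theta_p=\Theta(u,c)$. Together with Proposition \ref{standard} (i), this shows that
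$(u,c)\mapsto\Theta(u,c)$ is a local isomorphism to $\X$ wherever it is defined.

\begin{lem}\label{trivial}
In the family {\rm (I)}, for every $c$ the bundle $\E_p$ is trivial for generic $u$. In the family {\rm (II)},
if $e^{2\pi\ii\nu}$ is not an eigenvalue of $K$, then $\E_p$ is trivial at a generic point of $\{a=b=0\}$.
\end{lem}
\begin{pf}
Suppose not. Let $l\ge1$ be the largest integer such that, for all $p$ in the slice under consideration, the space $V_p$ of
sections divisible by $z^l$ is non-zero. By Grauert's theorem, on a dense open set the $V_p$ form a holomorphic vector bundle and no
non-zero section is divisible by $z^{l+1}$. There $\ell$ is injective on $V_p$, since $\ell(g)=0$ implies that $zg$ is a section.

Let $g$ be a local holomorphic section of this bundle and let $\CC c_j$ be a block. We have
$\p_{u_j}G_\pm=z\pi_jG_\pm$, where $\pi_j$ is the projection to $\CC e_j$. Hence
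\[
\eta\bigl(g(-z),\p_{u_j}g(z)\bigr)=-z\,\ell_j(g)^2+O(1).
\]
The left hand side is entire and divisible by $z^{2l}$. So it vanishes, and $\ell_j(g)=0$. In the family (I) this is a contradiction.

In the family (II) it shows that $\ell(g)$ lies in the block $\CC^2$, on which $U'=w$. Put $Lg:=zg'-B(z)g+wzg$. Then
\[
G_\pm Lg=\bigl(z\p_z-\mu'+z(w-U')\bigr)G_\pm g
\]
is bounded. So $L$ acts on $V_p$. Let $g$ be an eigenvector with eigenvalue $\kappa$. Then $g=z^\kappa e^{-wz}y(z)v$ for some
$v\ne0$, and $Kv=e^{-2\pi\ii\kappa}v$ since $g$ is single-valued. The component of $G_+g$ in $\CC^2$ is
$z^{\kappa+\widehat\mu}v_\Pi$, where $v_\Pi$ is the component of $v$ in $\Pi$. It has a non-zero limit, so $\kappa=\pm\nu$.
The set of eigenvalues of $K$ is closed under inversion, and we obtain a contradiction.
\qed
\end{pf}

\section{Orbits of the braid group}

In this section, we shall study the orbit of a single basis $c\in\B$.

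\subsection{Pairs and rotations}
A {\it pair} $\gamma=(\beta,i)$ assigns to $c$ the $i$-th and the $(i+1)$-st members $v_0,v_1$ of $\beta c$. Put
$s_\gamma:=(v_0,v_1)$, and let $\Pi$ be the plane they span. We call the pair, and also $\Pi$, {\it irrational} if
$s_\gamma\notin2\cos(\pi\QQ)$.

Assume that $s_\gamma\ne\pm2$. Then $SO(\Pi)\simeq\CC^*$ moves $c$ inside $\B$: we rotate $v_0$ and $v_1$, keep the other members of
$\beta c$, and apply $\beta^{-1}$. The braid $\beta^{-1}\sigma_i^2\beta$ acts as a rotation with eigenvalues $\lambda^{\pm1}$, where
\begin{equation}\label{lambda}
\lambda+\lambda^{-1}=2-s_\gamma^2 .
\end{equation}
It has infinite order if and only if the pair is irrational. An infinitesimal rotation moves $v_1$ in the direction of
\begin{equation}\label{direction}
2v_0-(v_0,v_1)v_1 .
\end{equation}

For $i<j$, let $\gamma_{ij}$ be the pair $(c_i,c_j)$ obtained by bringing $c_i$ to the position $j-1$ by a braid in $B_{j-1}$.
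Its rotations fix $c_{j+1},\dots,c_n$. By \eqref{direction}, we obtain the following:

\begin{lem}\label{frame}
If $s_{ij}\ne\pm2$ for all $i<j$, then the infinitesimal rotations of the pairs $\gamma_{ij}$ form a basis of the tangent
space of $\B$ at $c$. \qed
\end{lem}

All the numbers $s_\gamma$ lie in the finitely generated field $\QQ(s_{ij})$, which contains only finitely many elements of
$2\cos(\pi\QQ)$. The next lemma is due to Dubrovin--Mazzocco \cite{dm} for $n=3$ and to Stefanov \cite{st} in general
(see also \cite{mi}). We include a short proof.

\begin{lem}\label{irrational}
A basis of infinite type has an irrational pair.
\end{lem}
\begin{pf}
Suppose not. Then $S$ is real and its orbit is finite. Take any $k\ge2$ members of $c$ and make them consecutive.
Let $c'$ be this sequence, $D$ its span and $K_D$ the operator on $D$ with $[v,v']=[v',K_Dv]$.

The stabilizer $\Gamma\subset B_k$ of the Stokes matrix of $c'$ has finite index. For $\beta\in\Gamma$ we have
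$\beta c'=g_\beta c'$, where $g_\beta$ is an isometry of $(D,[\ ,\ ])$. It commutes with $K_D$. For a generalized eigenspace $V$ of $K_D$, the map
$h(\beta):=\log|\det(g_\beta|_V)|$ is a homomorphism $\Gamma\to\RR$. If $\beta\in\Gamma$ is conjugate in $B_k$ to a power of $\sigma_1^2$, then all
eigenvalues of $g_\beta$ have modulus one, because $s_\gamma\in[-2,2]$ in \eqref{lambda}. So $h(\beta)=0$.
The value at $\sigma_1^2$ of the transfer $B_k\to\RR$ of $h$ is a sum of such terms. Since the abelianization of $B_k$ is generated by
$\sigma_1$, the transfer vanishes.

The braid $\sigma_1^{-1}\cdots\sigma_{k-1}^{-1}$ sends $c'$ to $(K_Dc'_k,c'_1,\dots,c'_{k-1})$. Its $k$-th power $\zeta$ is central and sends $c'$ to
$K_Dc'$. The transfer takes the value $[B_k:\Gamma]h(\zeta)$ at $\zeta$. Therefore all eigenvalues of the real operator $K_D$ have modulus one, and $\det(1+K_D)\ge0$.

Thus all principal minors of $S+S^T$ are non-negative, and it is positive semi-definite. The same holds for its Galois conjugates.
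Its entries are algebraic integers. So, modulo the radical, the reflections preserve a lattice over the integers of a totally real
number field and a totally positive definite form. They generate a finite group, which is a contradiction.
\qed
\end{pf}

\subsection{Zariski closure of an orbit}
Let $(v_0,v_1)$ be an irrational pair. Define $v_l$, $l\in\ZZ$, by $v_{l+1}=s_\gamma v_l-v_{l-1}$. Up to signs, $(v_l,v_{l+1})$ is
obtained from $(v_0,v_1)$ by a braid. If a linear form $\phi$ is non-zero on $\Pi$, then $\phi(v_l)=A\rho^l+A'\rho^{-l}$, where $(A,A')\ne(0,0)$ and
$\rho+\rho^{-1}=s_\gamma$. Since $\rho$ is not a root of unity,
\begin{equation}\label{twice}
\text{the sequence $\phi(v_l)$ takes each value at most twice.}
\end{equation}

Put $D_j:=\CC c_1\oplus\dots\oplus\CC c_j$. An indecomposable sequence with a given irrational plane can be changed by a braid so that
\begin{equation}\label{chain}
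\text{$D_2$ is the given plane and no $c_{j+1}$ is orthogonal to $D_j$.}
\end{equation}

\begin{lem}\label{span}
Assume that $(c_1,\dots,c_k)$ is indecomposable and has an irrational pair. Let $\phi$ be a non-zero linear form on $D_k$.
Then $D_k$ is spanned by the irrational planes of $(c_1,\dots,c_k)$ on which $\phi$ is non-zero.
\end{lem}
\begin{pf}
Assume first that $\phi$ is non-zero on some irrational plane, and arrange \eqref{chain} for it. Suppose that $D_j$ is spanned by irrational planes of
$(c_1,\dots,c_j)$ on which $\phi\ne0$. One of them is not orthogonal to $c_{j+1}$. By \eqref{twice}, for all but finitely many of its vectors $v_l$,
the pair $(v_l,c_{j+1})$ is irrational and $\phi(v_l)\ne0$. So the same property holds for $D_{j+1}$, and by induction for $D_k$.
In particular, the irrational planes span $D_k$. Hence every $\phi\ne0$ satisfies our assumption.
\qed
\end{pf}

Let $\B^\circ$ be the union of the component of $\B$ through $c$ and its images under the changes of signs. It is invariant under $B_n$. Indeed, a
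semi-orthonormal basis of a plane is determined up to a sign by a point of the conic $[v,v]=1$, which is connected modulo $\pm1$.

\begin{prop}\label{dense}
Let $c$ be indecomposable and of infinite type. Then its orbit under braids and changes of signs is Zariski dense in $\B^\circ$.
\end{prop}
\begin{pf}
By Lemma \ref{irrational}, we may assume \eqref{chain}. The Zariski closure of the orbit is smooth at some point of the orbit, and hence at $c$.
Let $W$ be its tangent space at $c$. It contains the infinitesimal rotation of every irrational pair, since an element of infinite order generates a
Zariski dense subgroup of $\CC^*$.

Let $W_k$ be the space of tangent vectors of $\B$ at $c$ which fix $c_{k+1},\dots,c_n$. It has dimension $k(k-1)/2$, and $W_2\subset W$.
Suppose that $W_k\subset W$, and put $v:=c_{k+1}$. By Lemma \ref{span} for $\phi=(\ \cdot\ ,v)$ and by \eqref{twice}, $D_k$ is spanned by vectors $v'$ such that
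$(v',v)$ is an irrational pair obtained by a braid in $B_k$. The corresponding elements of $W\cap W_{k+1}$ move $v$ in the directions $2v'-(v',v)v$,
which span a space of dimension $k$. Hence $W_{k+1}\subset W$. By induction, $W$ is the whole tangent space.
\qed
\end{pf}

For three consecutive members of a basis, consider the triplet $(s_{12},s_{13},s_{23})$ of their pairings. The braids
$\sigma_2^{-1}\sigma_1^{-1}$ and $\sigma_1$ change it respectively to
\begin{equation}\label{triple}
(s_{23},-s_{12},-s_{13})\quad\text{and}\quad(-s_{12},\,s_{23},\,s_{13}-s_{12}s_{23}).
\end{equation}

\begin{cor}\label{nonzero}
Assume moreover that $n\ge3$. Then every $s_\gamma$ is non-constant on each component of $\B^\circ$. If $(\ ,\ )$ has rank at least three, then, for
any three consecutive members of $\beta c$, the function
\[
Q:=\frac{s_{13}^2+s_{23}^2-s_{12}s_{13}s_{23}}{4-s_{12}^2}
\]
is neither identically $0$ nor identically $1$ on such a component.
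\end{cor}
\begin{pf}
An identity which is insensitive to signs and holds on one component for one pair, or for one triplet, holds on $\B^\circ$ for all of them.
By \eqref{twice}, the $s_\gamma^2$ take infinitely many values at $c$. This gives the first statement.

If $Q=0$, then \eqref{triple} gives $s_{12}^2=s_{13}^2=s_{23}^2=(s_{13}-s_{12}s_{23})^2$. Together with $Q=0$, this implies $s_{12}^4=4s_{12}^2$, which is impossible.

The Gram determinant of the three vectors is $2(4-s_{12}^2)(1-Q)$. Suppose that $Q=1$, and take a point with $s_{12}\ne\pm2$ and all $s_{ij}\ne0$ for $i<j$.
For $j\ge3$, the projection of $c_j$ to the orthogonal complement of $D_2$ is isotropic. So is that of $c_i-s_{ij}c_j$ for $3\le i<j$.
Hence these projections are mutually orthogonal, and $(\ ,\ )$ has rank two.
\qed
\end{pf}

\section{Proof of Theorem \ref{main}}

Let $\A\subset\prod\B^{(k)}$ be the set of all ${\bf c}'$ such that $f(\Theta(u,{\bf c}'))=0$ wherever it is defined.
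By Lemma \ref{trivial}, the domain of definition is a non-empty connected open subset of $\C$. So it is enough to test the
vanishing on a small open set. Hence $\A$ is a closed analytic subset containing ${\bf c}$. It is invariant under the changes of signs and, by
Proposition \ref{standard} (iii), under the diagonal action of $B_n$. We shall show that $\A$ contains a neighborhood of ${\bf c}$.

\subsection{Invariance under rotations}
A value $s$ is called {\it good} for the $k$-th spectrum if the solutions $\lambda$ of $\lambda+\lambda^{-1}=2-s^2$ are neither roots of unity nor
eigenvalues of $K^{(k)}$. A pair $\gamma$ is {\it good} at ${\bf c}'$ if $s_\gamma^{(k)}$ is good for every $k$.
In this case, order the two isotropic lines of each $\Pi^{(k)}$. This identifies $\prod SO(\Pi^{(k)})$ with $(\CC^*)^m$, and $\beta^{-1}\sigma_i^2\beta$
acts by an element $(\lambda_1,\dots,\lambda_m)$.

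\begin{prop}\label{twist}
Let $\gamma$ be good at ${\bf c}'\in\A$. Let $\tau\in(\CC^*)^m$ satisfy $\prod\tau_k^{j_k}=1$ for all $j\in\ZZ^m$ such that $\prod\lambda_k^{j_k}$ is a root of unity.
Then $\tau\cdot{\bf c}'\in\A$.
\end{prop}
\begin{pf}
We may assume that $\beta=1$. Take the family (II) for each $k$, with common $u':=((u_j)_{j\ne i,i+1},w)$ and separate $\nu_k,a_k,b_k$.
The statement does not depend on the orderings of the lines, so we may assume that $\tau_k$ acts as $D_{\tau_k}$. Then the condition on $j$ reads $\sum j_k\nu_k\in\QQ$.

Substitute \eqref{ab} with $x=e^\xi$ in $f(\Theta_{p_1},\dots,\Theta_{p_m})$, and call the result $f_\tau(u',\xi)$. Since $\sqrt{|a_kb_k|}=|x|/2$, the admissible $(u',\xi)$ form
a connected manifold. For $|\im\xi|<\pi/2$, Lemma \ref{model} and Proposition \ref{bundle} give
\begin{equation}\label{ftau}
f_\tau(u',\xi)=f(\Theta(u,\tau\cdot{\bf c}')),\quad u_i=w-x/2,\ u_{i+1}=w+x/2,
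\end{equation}
where one side exists if and only if the other does. So $f_\tau$ is holomorphic off a proper analytic subset, and $f_1=0$.

By Lemma \ref{trivial}, for $u'$ in some non-empty open set the function $f(\Theta_{p_1},\dots,\Theta_{p_m})$ is a convergent power series in
$a_1,b_1,\dots,a_m,b_m$. By \eqref{nu}, for small $\epsilon>0$ all the numbers $(1\pm2\nu_k)(1+\epsilon\ii)$ have positive real parts.
Hence all $a_k,b_k$ tend to $0$ along the ray $\xi=-r(1+\epsilon\ii)$, $r\to+\infty$. Near the far part of this ray we have an absolutely convergent expansion
\[
f_\tau=\sum_{j,l\in\ZZ_{\ge0}^m}f_{jl}(u')\prod_k\tau_k^{2(j_k-l_k)}\,e^{\omega(j,l)\xi},
\]
where the $f_{jl}$ do not depend on $\tau$ and
\[
\omega(j,l):=\sum_k(j_k+l_k)+2\sum_k(j_k-l_k)\nu_k .
\]
The real parts of $\omega(j,l)(1+\epsilon\ii)$ tend to $+\infty$. If $\epsilon$ avoids a countable set, they are distinct for distinct values of $\omega$.
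Since $f_1=0$, for each value of $\omega$ the finite sum of the corresponding $f_{jl}$ vanishes. By the assumption on $\tau$, the factor
$\prod\tau_k^{2(j_k-l_k)}$ depends only on $\omega(j,l)$. Therefore $f_\tau$ vanishes on an open set, and hence identically.
The statement follows from \eqref{ftau}.
\qed
\end{pf}

\subsection{A maximal subvariety of $\A$}
\begin{lem}\label{allgood}
There is a point in the orbit of ${\bf c}$ at which all the pairs $\gamma_{ij}$ are good.
\end{lem}
\begin{pf}
The components of the Zariski closure of the orbit are permuted transitively by braids and changes of signs. By Proposition \ref{dense}, each of them dominates a
component of every $\B^{\circ(k)}$. So all $s_{ij}^{(k)}$, $i<j$, are non-constant on it. Their values on the orbit lie in a finitely generated field, in which all but
finitely many elements are good.
\qed
\end{pf}

We replace ${\bf c}$ by such a point. This preserves the hypotheses of Theorem \ref{main} and does not affect what we have to prove.
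Choose an irreducible closed algebraic subvariety $Z\subset\prod\B^{(k)}$ of maximal dimension such that ${\bf c}\in Z\subset\A$.

Let $\gamma$ be a pair which is good at some point of $Z$. Let $\widetilde Z$ be an irreducible finite covering of the open subset
$\{s_\gamma^{(k)}\ne\pm2\text{ for all }k\}$ of $Z$ on which the isotropic lines are ordered. Put
\[
\Lambda_\gamma:=\Bigl\{j\in\ZZ^m\ \Big|\ \prod\lambda_k^{j_k}\text{ is identically a root of unity on }\widetilde Z\Bigr\}.
\]
This sublattice is saturated and contains no coordinate vector. So its annihilator $T_\gamma\subset(\CC^*)^m$ is a torus which maps onto each factor.

\begin{lem}\label{invariant}
The variety $Z$ dominates a component of each $\B^{\circ(k)}$. Every pair $\gamma$ is good at some point of $Z$, and $T_\gamma\cdot\widetilde Z\subset Z$.
\end{lem}
\begin{pf}
Let $\gamma$ be good at some point of $Z$. Outside a countable union of proper subvarieties of $\widetilde Z$, it is good, and $\prod\lambda_k^{j_k}$ is a root of unity
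only for $j\in\Lambda_\gamma$. Since $\A$ is closed, Proposition \ref{twist} shows that it contains the closure of the constructible set $T_\gamma\cdot\widetilde Z$.
This closure is an irreducible variety containing $Z$, and so it is $Z$.

This applies to the $\gamma_{ij}$. By Lemma \ref{frame}, each projection of $Z$ has full dimension. By Corollary \ref{nonzero}, all $s_\gamma^{(k)}$ are then
non-constant on $Z$, so every pair is good somewhere.
\qed
\end{pf}

If $m=1$, this already finishes the proof. From now on, we assume that $m\ge2$.

\subsection{Separation of the factors}
\begin{lem}\label{forms}
Let $g_k(\tau)=A_k\tau^{d_k}+A'_k\tau^{-d_k}$ be finitely many Laurent polynomials with $d_k\ne0$ and $A_kA'_k\ne0,1$. If local branches of the forms
$dg_k/\sqrt{g_k^2-4}$ are linearly dependent over $\CC$, then $g_k=\pm g_l$ for some $k\ne l$.
\end{lem}
\begin{pf}
We may assume that $d_k>0$. The function $g_k^2-4$ has $4d_k$ simple zeros in $\CC^*$. Square roots of functions which differ modulo squares are linearly
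independent over $\CC(\tau)$. So we may assume that all these sets of zeros coincide. Then $d_k=d$ and $g_k^2-4=C_k^2(g_1^2-4)$ for constants $C_k$.
Comparing the coefficients, we can choose the sign of $C_k$ so that
\[
g_k=C_k(A_1\tau^d+\varepsilon_kA'_1\tau^{-d}),\quad \varepsilon_k=\pm1,\quad C_k^2\bigl(2-(1-\varepsilon_k)A_1A'_1\bigr)=2 .
\]
Thus $\varepsilon_k$ determines $g_k$ up to sign. The $k$-th form is, up to sign, the differential of $A_1\tau^d+\varepsilon_kA'_1\tau^{-d}$ divided by $\sqrt{g_1^2-4}$.
The forms for $\varepsilon_k=1$ and $\varepsilon_k=-1$ are independent. Hence two of the $\varepsilon_k$ are equal.
\qed
\end{pf}

We write $k\sim_\gamma l$ if $s_\gamma^{(k)}=\pm s_\gamma^{(l)}$ on $Z$.

\begin{lem}\label{coincide}
The following hold.
\begin{enumerate}
\item If $0\ne j\in\Lambda_\gamma$, then $k\sim_\gamma l$ for some $k\ne l$ in the support of $j$.
\item Let $\delta=(\beta,i)$ and $\gamma=(\beta,i+1)$. If $k\sim_\gamma l$, then $k\sim_\delta l$.
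\end{enumerate}
\end{lem}
\begin{pf}
Statement (i) depends only on the functions $s_\gamma^{(k)}$. Since $n\ge3$, we may assume in both statements that $\delta=(v_1,v_2)$ and $\gamma=(v_2,v_3)$ for three
consecutive members of a basis. Take a one-parameter subgroup $\tau\mapsto(\tau^{d_k})$ of $T_\delta$ with all $d_k\ne0$. By Lemma \ref{invariant}, its orbit
through a general point of $Z$ lies in $Z$. In each factor write $v_2=v^++v^-$ according to the isotropic lines of the plane of $\delta$. Along the orbit,
\[
s_\gamma^{(k)}=A_k\tau^{d_k}+A'_k\tau^{-d_k},\quad A_k=(v^+,v_3),\quad A'_k=(v^-,v_3).
\]
Since $(v^+,v^-)=1$, the product $A_kA'_k$ is half of the square of the orthogonal projection of $v_3$ to that plane. It is thus equal to $Q^{(k)}$, which is
neither $0$ nor $1$ by Corollary \ref{nonzero}.

By \eqref{lambda}, we have $d\lambda/\lambda=\pm2\,ds_\gamma/\sqrt{s_\gamma^2-4}$. Hence $j\in\Lambda_\gamma$ gives a linear relation among these forms. By Lemma \ref{forms},
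at a general point of $Z$ we have $s_\gamma^{(k)}=\pm s_\gamma^{(l)}$ for some $k\ne l$ in the support of $j$. Since $Z$ is irreducible, we obtain (i).

In (ii) we may assume that $k\ne l$. We get $d_k^2=d_l^2$ for all the subgroups above. These are Zariski dense in the lattice of one-parameter subgroups of $T_\delta$.
So one of the characters $\tau_k\tau_l^{\pm1}$ is trivial on $T_\delta$, and it lies in $\Lambda_\delta$. Now apply (i) to $\delta$.
\qed
\end{pf}

Suppose that $\Lambda_{\gamma_{ij}}\ne0$ for some $i<j$. By Lemma \ref{coincide} (i), there are $k\ne l$ for which $s_{ij}^2$ is the same function on $Z$ in the $k$-th and the
$l$-th factors. By Lemma \ref{coincide} (ii) and the first transformation in \eqref{triple}, if this holds for one entry of a triplet, then it holds for all three.
So it holds for all entries of the Stokes matrix. By the second transformation in \eqref{triple}, the products $s_{1i}s_{1j}s_{ij}$, $1<i<j$, are also the same in the two factors.
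Put $\varepsilon_1:=1$ and $\varepsilon_j:=s_{1j}^{(l)}/s_{1j}^{(k)}=\pm1$. Then
\[
s_{ij}^{(l)}=\varepsilon_i\varepsilon_j\,s_{ij}^{(k)}
\]
on $Z$, and in particular at ${\bf c}$. This contradicts the hypothesis.

Therefore $T_{\gamma_{ij}}=(\CC^*)^m$ for all $i<j$. By Lemma \ref{invariant} and Lemma \ref{frame}, $Z$ is a component of the smooth variety $\prod\B^{(k)}$.
So $\A$ contains a neighborhood of ${\bf c}$, and Theorem \ref{main} is proved.

\section{Differential equations for Frobenius potentials}

In this section, we shall draw consequences of Theorem \ref{main}.

\subsection{Transcendence degree}
\begin{cor}\label{trdeg}
Under the hypotheses of Theorem \ref{main} on ${\bf c}$, the entries of the coefficients of $\Theta(u,{\bf c})$, as functions of $u$, generate a field of transcendence degree
$n+mn(n-1)/2$ over $\CC$.
\end{cor}
\begin{pf}
The map $(u,{\bf c}')\mapsto\Theta(u,{\bf c}')$ is a local isomorphism to the subvariety of $\prod\X^{(k)}$ where the $U^{(k)}$ have the same characteristic polynomial.
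By Theorem \ref{main}, the Zariski closure of $\{\Theta(u,{\bf c})\}$ is a component of it of the stated dimension.
\qed
\end{pf}

Equal Stokes matrices correspond to Schlesinger transformations, of which the symmetries in \cite[Appendix B]{d1} are examples. They give the opposite behavior:

\begin{prop}\label{same}
If $S^{(1)}$ and $S^{(2)}$ agree up to signs, then the coefficients of $\Theta(u,c^{(1)})$ and those of $\Theta(u,c^{(2)})$ generate the same field.
\end{prop}
\begin{pf}
After changing signs, the linear map $\varphi$ with $\varphi(c^{(1)})=c^{(2)}$ preserves $[\ ,\ ]$ and intertwines the operators $K$. So
$g:=y^{(2)}\varphi(y^{(1)})^{-1}$ is a Laurent polynomial in $z$, independent of $u$, and $g(-z)^*g(z)=1$. The matrix $\Psi:=\Theta^{(2)}g(\Theta^{(1)})^{-1}$ has an
invertible limit at infinity in the upper half-plane, and in the lower one by unitarity. Hence it is a polynomial in $1/z$ of bounded degree.
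By Liouville's theorem, it is the only polynomial in $1/z$ such that $\Psi\Theta^{(1)}g^{-1}=1+O(z)$. This is a finite linear system for its coefficients.
So they, and the coefficients of $\Theta^{(2)}$, lie in the field generated by those of $\Theta^{(1)}$. The converse follows by symmetry.
\qed
\end{pf}

\subsection{Equations for one potential}
In this subsection, $M$ is a calibrated semisimple Frobenius manifold of dimension $n\ge3$ whose basis $c$ is indecomposable and of infinite type.

\begin{cor}\label{pde}
Let $\Phi$ be a polynomial in the derivatives of order at least three of an unknown function of $t$, whose coefficients are entire functions of $t$ and of the derivatives of
order at most two. If $\F$ satisfies $\Phi=0$, then so does the potential \eqref{pot} of every calibrated semisimple Frobenius manifold with the same spectrum and unit
whose basis is close to $c$.
\end{cor}
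\begin{pf}
Where the $u_i$ are distinct, $\Delta:=\det(e,Ue,\dots,U^{n-1}e)$ is non-zero, and $C_\alpha$ is the unique endomorphism commuting with $U$ such that $C_\alpha e=\p_\alpha$.
So $\Delta C_\alpha$ is given by a regular function on $\X$. By \eqref{cal}, \eqref{pot} and \eqref{grad}, the product of $\Phi$ and a large power of $\Delta$ is the pull-back of a
holomorphic function on $\X$ which does not depend on $M$. Apply Theorem \ref{main} with $m=1$.
\qed
\end{pf}

\begin{cor}\label{hessian}
Assume that no two eigenvalues of $\mu$ differ by an integer $\ge2$, except possibly for simple eigenvalues $-1$ and $1$. Then no non-zero entire function on
$\CC^{n(n+1)/2}$ vanishes on $(\p_\alpha\p_\beta\F)_{\alpha\le\beta}$.
\end{cor}
\begin{pf}
The recursion \eqref{rec} determines $\Theta$ from $\Theta_1$, except possibly for the component of $\Theta_2$ which maps the $(-1)$-eigenline of $\mu$ to the $1$-eigenline.
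This component is self-adjoint, so it is determined by $\Theta_2+\Theta_2^*=\Theta_1^2$. Thus $\Theta\mapsto\Theta_1$ is injective. Near our calibration, $\X$ is a manifold of dimension
$n(n+1)/2$, and so this map to the self-adjoint endomorphisms is open. Apply Theorem \ref{main} and \eqref{grad}.
\qed
\end{pf}

\begin{cor}\label{linear}
Assume that $(\ ,\ )$ has rank at least three. Let $\mathcal K$ be the field generated over $\CC(u)$ by the entries of a fundamental solution of an integrable linear system whose
coefficients are algebraic functions of $u$. Then the $\p_\alpha\p_\beta\F$ are not all algebraic over $\mathcal K$.
\end{cor}
\begin{pf}
Otherwise, by analytic continuation in the space of ordered $u$, all branches of $U$ are algebraic over the field generated by fundamental solutions of the finitely many conjugate
systems. This field has finite transcendence degree.

The pure braid group has finite index in $B_n$. So, by Proposition \ref{dense} and Corollary \ref{nonzero}, for every $m$ there are $m$ branches no two of whose Stokes matrices agree
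up to signs. The matrix $U$ determines $S$ up to signs, and $S$ is not locally constant on $\B^\circ$. By Theorem \ref{main}, the entries of the $m$ branches of $U$ then generate a field
of transcendence degree at least $m$. This is a contradiction.
\qed
\end{pf}

\section{Fano manifolds and singularities}

In this section, we shall check the hypotheses of Theorem \ref{main} for the two main geometric classes of Frobenius manifolds.

\subsection{Stokes matrices of geometric origin}
\begin{prop}\label{fano}
Let $X$ be a Fano manifold of dimension $d\ge2$ whose even big quantum cohomology converges and is generically semisimple. Then its Stokes matrix is indecomposable and of
infinite type, and $S+S^T$ has rank at least three.
\end{prop}
\begin{pf}
Here $\mu=p-d/2$ on $H^{2p}(X)$, and one can take $R=R_1=c_1(X)\cup$ by \cite[Lecture 2]{d2}. So $K=(-1)^de^{2\pi\ii R}$ and $R^d\ne0$. The rank of $1+K$ is $n\ge3$ for even $d$, and
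it is ${\rm rank}\,R\ge d\ge3$ for odd $d$.

The element $-K=r_1\cdots r_n$ acts trivially on the radical. If its $l$-th power acts trivially on the quotient, then $((-K)^l-1)^2=0$, and so $R^2=0$.
Hence $S$ is of infinite type.

Suppose that $c$ splits into two non-empty orthogonal subsets, and let $\varpi$ be the projection to the span of one of them. Then $[\varpi v,v']=[v,\varpi v']$, so $\varpi$ commutes with $K$ and with $R$.
By the hard Lefschetz theorem, the filtration by the subspaces $H^{\ge2p}(X)$ is the weight filtration of $R$, and so $\varpi$ preserves it. Hence $y\varpi y^{-1}=z^\mu\varpi z^{-\mu}$ is a
polynomial in $z$ whose constant term preserves the degree. The function $\Psi:=Y\varpi Y^{-1}$ is entire and satisfies $\Psi(-z)^*=\Psi(z)$. In the upper half-plane it tends to a sum of
spectral projections of $U$, that is, to the multiplication by an idempotent different from $0$ and $e$. So $\Psi$ is constant, and this idempotent is $\Psi(0)e\in H^0(X)=\CC e$.
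This is a contradiction.
\qed
\end{pf}

\begin{prop}\label{sing}
The same conclusions hold for the Frobenius manifold of an isolated hypersurface singularity with a primitive form, if the singularity is neither simple nor simple elliptic.
\end{prop}
\begin{pf}
Up to sign, $S+S^T$ is the intersection matrix of a distinguished basis of vanishing cycles for a suspension in an odd number of variables (see \cite[Section 8]{h}).
We use three classical facts (see \cite{agv,eb}). The Coxeter--Dynkin diagram is connected. The intersection form is semi-definite only for simple and simple elliptic
singularities. Every non-simple singularity deforms to a simple elliptic one, so that its Milnor lattice contains $E_6$.

It remains to show that the reflection group is infinite. Otherwise, it preserves a positive definite form $\langle\ ,\ \rangle$ on the real Milnor lattice modulo the radical. Then
$(v,c_i)=2\langle v,c_i\rangle/\langle c_i,c_i\rangle$. Since the diagram is connected, all $\langle c_i,c_i\rangle$ are equal. So $(\ ,\ )$ is semi-definite, which is a contradiction.
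\qed
\end{pf}

\begin{cor}\label{examples}
Let $\F$ be the genus zero Gromov--Witten potential of a del Pezzo surface or of $\PP^1_{a_1,a_2,a_3}$ with $\sum1/a_i<1$, or the potential of a plane curve singularity which is neither
simple nor simple elliptic. Then no non-zero entire function vanishes on $(\p_\alpha\p_\beta\F)_{\alpha\le\beta}$.
\end{cor}
\begin{pf}
The quantum cohomology of a del Pezzo surface converges \cite{i} and is generically semisimple \cite{bm}. The eigenvalues of $\mu$ are $0$ and the simple eigenvalues $\pm1$.
By Shiraishi--Takahashi \cite[Theorem 4.1]{sht}, the Frobenius manifold of $\PP^1_{a_1,a_2,a_3}$ with $\sum1/a_i<1$ is isomorphic to that of the cusp singularity
$T_{a_1,a_2,a_3}$ with its canonical primitive form, whose exponents lie in $[1,2]$. The exponents of a plane curve singularity lie in $(0,2)$. For a singularity, the eigenvalues of $\mu$ are the
exponents shifted by a constant. Thus Corollary \ref{hessian} applies in each case, by Propositions \ref{fano} and \ref{sing}. A quadratic change of $\F$ only translates the Hessian.
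\qed
\end{pf}

\subsection{Rational plane curves}
Let $N_d$ be the number of rational plane curves of degree $d$ through $3d-1$ general points. Put
\[
\phi(q):=\sum_{d\ge1}\frac{N_d}{(3d-1)!}q^d,\quad \phi_l:=\Bigl(q\frac{d}{dq}\Bigr)^l\phi .
\]
The WDVV equation for $\PP^2$ is Kontsevich's equation \cite{km,di}:
\begin{equation}\label{kont}
(27+2\phi_1-3\phi_2)\phi_3=6\phi_0-33\phi_1+54\phi_2+\phi_2^2 .
\end{equation}

\begin{cor}\label{kontsevich}
No non-zero entire function on $\CC^4$ vanishes on $(q,\phi_0,\phi_1,\phi_2)$. The sequence $N_d$ satisfies no linear recurrence with polynomial coefficients.
\end{cor}
\begin{pf}
We have $\F=\frac12(t_0^2t_2+t_0t_1^2)+t_2^{-1}\phi(q)$ with $q=t_2^3e^{t_1}$. Its second derivatives are
\[
t_2,\quad t_1,\quad t_0,\quad t_0+\frac{\phi_2}{t_2},\quad \frac{3\phi_2-\phi_1}{t_2^2},\quad \frac{9\phi_2-9\phi_1+2\phi_0}{t_2^3}.
\]
So $(q,\phi_0,\phi_1,\phi_2)$ is obtained from them by an entire map $\CC^6\to\CC^4$ whose image contains $\{q\ne0\}$. The first statement follows from Corollary \ref{examples}.

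A linear recurrence for $N_d$ gives one for $N_d/(3d-1)!$, and hence a linear relation among the $\phi_l$ over $\CC[q]$. By \eqref{kont} and induction, for $l\ge3$ the function $\phi_l$ is a
rational function of $\phi_0,\phi_1,\phi_2$ with a pole of order exactly $2l-5$ along $27+2\phi_1-3\phi_2=0$. Since $q,\phi_0,\phi_1,\phi_2$ are algebraically independent, there is no such relation.
\qed
\end{pf}

\end{document}
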